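\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathrm D}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dev}{\mathfrak d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Solution of a packing problem]{Solution of the packing problem for holomorphic curves in large odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
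\maketitle

\begin{abstract}
We determine the holomorphic capacity of $\C P^N$ exactly for every sufficiently large odd $N$. It is attained by the theta embedding of the equianharmonic elliptic curve, and the optimal curve is essentially unique. This also gives the exact value of Gromov's mean dimension of the space of Brody curves in these dimensions. The proof combines linear programming bounds for circle packing with a crystallization argument for the Weyl symbol of a holomorphic curve.
\end{abstract}

\section{Main results}

\subsection{Introduction}
Let $f=[F]:\C\to\C P^N$ be a holomorphic curve, where $F:\C\to\C^{N+1}\setminus\{0\}$ is entire. Its energy density for the Fubini--Study metric is $|df|^2=\frac1{4\pi}\Delta\log|F|^2$. We call $f$ a \textit{Brody curve} if $|df|\le1$. Tsukamoto [T1] introduced the \textit{packing density} and the \textit{holomorphic capacity}
\[
\rho(f)=\limsup_{r\to\infty}\frac1{\pi r^2}\int_{|z|\le r}|df|^2,\qquad
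\rho(\C P^N)=\sup_{f\text{ Brody}}\rho(f),
\]
and posed the problem of finding $\rho(\C P^N)$. He proved that $0<\rho(\C P^N)<1$, that $\rho(\C P^N)\to1$, and that $\rho(\C P^1)\le1-10^{-100}$.

The problem gained importance through Gromov's question on the mean dimension of the space $\mathcal M(\C P^N)$ of Brody curves [G]. By [MT, T3],
\begin{equation}\label{mdim}
\dim(\mathcal M(\C P^N):\C)=2(N+1)\rho(\C P^N).
\end{equation}
As far as we know, neither side has been computed for any $N$. For $N=1$, an equianharmonic elliptic function of packing density $0.61501\ldots$ is proposed in [T2] as a candidate for the optimum.

\subsection{The value of the holomorphic capacity}
Put $n=N+1$ and
\begin{equation}\label{Mn}
q=e^{-\pi n/\sqrt3},\qquad
M=2\sqrt3\,\pi n\sum_{k\ge1}k\left(\frac{q^k}{1-q^k}-\frac{q^{3k}}{1-q^{3k}}\right).
\end{equation}
Let $f_n$ be the theta embedding of degree $n$ of the equianharmonic elliptic curve (Section 2.2), scaled so that $\max|df_n|=1$.

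\begin{theorem}\label{main}
For every sufficiently large odd $N$,
\[
\rho(\C P^N)=\rho(f_n)=\frac1{1+M}.
\]
\end{theorem}

\begin{theorem}\label{unique}
For these $N$, let $f$ be a random Brody curve in $\C P^N$ whose law is translation invariant. If $\E|df|^2(0)=\rho(\C P^N)$, then almost surely $f$ equals $f_n$, up to a rigid motion of $\C$ and a unitary transformation of $\C P^N$.
\end{theorem}

The threshold for $N$ comes from a compactness argument and is not explicit. For $N=1$ the formula gives $0.61501\ldots$, but we do not prove that case. The case of even $N$ also remains open.

\subsection{Applications}
Formula \eqref{mdim} and the gap theorem of [T1] give the following.

\begin{corollary}
For every sufficiently large odd $N$ we have $\dim(\mathcal M(\C P^N):\C)=2(N+1)/(1+M)$. Moreover, every holomorphic map $f$ from a flat elliptic curve $E$ to $\C P^N$ satisfies
\[
\|df\|_\infty^2\ge(1+M)\,\frac{\deg f}{\operatorname{vol}E},
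\]
and the constant is sharp.
\end{corollary}

\subsection{The method and earlier work}
We attach to a curve a function $a$, its \textit{symbol}. The spectral measure of $a$ behaves like the pair correlation of a circle packing, so the bound of Cohn and Elkies [CE] applies to it. We use the sharp planar auxiliary functions of OpenAI [O1, O2], whose construction is computer-assisted. Linear programming has been applied to such phase space correlations by Burchards [Bu] for quantum codes, and in recent work on the Abrikosov constant, for example [DS].

Those arguments bound quadratic quantities. The condition $|df|\le1$ is pointwise, and to use it we must locate the maxima of $|df|$. We therefore prove that a good curve is locally hexagonal, with estimates linear in its defect. This general plan resembles Theil's proof of crystallization [Th]. Section 5 also uses Delsarte's method for spherical codes [DGS] and the transversality of arcs familiar from [Fe].

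\subsection{Organization of the paper}
Section 2 reduces the theorems to a statement on random curves. Section 3 develops the general theory of the symbol. Section 4 applies linear programming, Section 5 proves crystallization, and Section 6 uses the bound on $|df|$. Section 7 concludes the proof.

\section{Theta curves and random curves}
From now on $n$ is even and large.

\subsection{Fourier calculus}
Put $[\xi,z]=\Im\bar\xi z$, $\xi\cdot z=\Re\bar\xi z$ and $e_\xi(z)=e^{2\pi i[\xi,z]}$. Fourier transforms, spectra and multipliers $m(\D)e_\xi=m(\xi)e_\xi$ refer to these characters. Set
\begin{gather*}
R^2=2n/\sqrt3,\qquad \nu=\pi R^2/2,\qquad \tau=2\nu q,\\
s(\xi)=|\xi|^2/R^2-1,\qquad y=\nu s,\qquad \gamma(\xi)=e^{-\pi|\xi|^2/2}=qe^{-y}.
\end{gather*}
The twisted product of bounded band-limited functions is defined by $e_\xi\star e_{\xi'}=e^{\pi i[\xi,\xi']}e_{\xi+\xi'}$. It is associative, and
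\[
\overline{g\star g'}=\bar g'\star\bar g,\qquad e_\xi\star g=e_\xi\,g(\cdot-\xi/2),\qquad g\star e_\xi=e_\xi\,g(\cdot+\xi/2).
\]
The functions $g\star g'$ and $gg'$ have the same integral when it converges, and the same mean when they are stationary.

A \textit{Fock vector} is a bounded function $v=Fe^{-\pi|z|^2/2}$ with $F:\C\to\C^n$ entire. Its symbol $a^v$ is the distribution with $|v|^2=\gamma(\D)a^v$. Put $\Op(e_\xi)v(z)=e^{\pi i[\xi,z]}v(z-\xi)$ and extend linearly. The Weyl calculus [Fo] gives
\begin{gather}
\langle\Op(g)v,\Op(g')v\rangle=\gamma(\D)(g\star a^v\star\bar g'),\label{weyl}\\
e^{\pi i[\zeta,x]}\langle v(x+\zeta/2),v(x-\zeta/2)\rangle=\gamma(\D-\zeta)a^v(x).\label{amb}
\end{gather}

\subsection{The theta curve}
Let $\omega=e^{2\pi i/3}$ and $\Lambda=R\,\mathbb Z[\omega]$. This lattice has covolume $n$. Since $n$ is even, $e_\lambda\star e_{\lambda'}=e_{\lambda+\lambda'}$ on $\Lambda$. The scalar Fock functions fixed by all $\Op(e_\lambda)$ form the $n$-dimensional space of theta functions. Its reproducing kernel is the periodization of the Fock kernel, so an orthonormal basis has symbol $\sum_\Lambda e_\lambda$. Up to scaling, this basis defines $f_n$.

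A \textit{chart} $\theta$ consists of a rotated copy $\Lambda_\theta$ of $\Lambda$ and a point $z_\theta\in\C/n^{-1}\Lambda_\theta$. Put $e^\theta_\lambda=e_\lambda(\cdot-z_\theta)$. The \textit{first shell} consists of the six shortest vectors $\lambda_0,\dots,\lambda_5$, in counterclockwise order, and we write $e_j=e^\theta_{\lambda_j}$. The corresponding theta curve has
\[
a_\theta=\sum_{\Lambda_\theta}e_\lambda^\theta,\qquad b_\theta=\sum_je_j,\qquad B_\theta=\gamma(\D)a_\theta,
\]
and its energy density is $1+X_\theta$, where $X_\theta=\frac1{4\pi}\Delta\log B_\theta$.

In the variable $Rz$ we have $X_\theta/\tau=-b_\theta+O(q)$ in $C^2$. The minimum $-3$ of $b_\theta$ is nondegenerate and is attained on the \textit{honeycomb}, where $e_0=e_2=e_4=\omega^{\pm1}$. By threefold symmetry these points are critical for $B_\theta$, so they are the maxima of $X_\theta$. At these points
\[
B_\theta=\sum_{k,l}\omega^{k-l}q^{k^2+kl+l^2}=\prod_{k\ge1}\frac{(1-q^k)^3}{1-q^{3k}}
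\]
by [BBG], and $X_\theta=-\pi R^2q\,\frac{d}{dq}\log B_\theta$. Hence $\max X_\theta=M$ and $\rho(f_n)=1/(1+M)$.

Put $\kappa=M/\tau=3+O(q)$ and $Y_\theta=\kappa-X_\theta/\tau$. Let $\mu_\theta$ be counting measure on the honeycomb, normalized to have mean one. Its Fourier coefficients on the first shell are $-1/2$.

\subsection{Reduction of the theorems}
\begin{proposition}\label{key}
Let $f$ be a random holomorphic curve in $\C P^{n-1}$ with translation invariant law. Suppose that $|df|^2=1+X$, with $\E X=0$ and $X\le M$. Then almost surely $X=X_\theta$ for some chart $\theta$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{unique}]
Suppose that a Brody curve has packing density $\rho>1/(1+M)$. Average its translates over suitable large disks and pass to a limit. This gives an invariant law with $\E|df|^2(0)=\rho$. After rescaling we have $\E X=0$ and $X\le1/\rho-1<M$, which contradicts Proposition \ref{key}. In the case of equality the proposition gives $X=X_\theta$, and Calabi's rigidity theorem [C] identifies the curve.
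\end{proof}

The rest of the paper proves Proposition \ref{key}. Put
\[
Y=\kappa-X/\tau,\qquad\text{so that}\qquad Y\ge0,\quad \E Y=\kappa .
\]

\subsection{Conventions}
The positive constants $C,c$ do not depend on $n$ or on the law of $f$. Random variables are evaluated at the origin unless another base point is indicated.

A \textit{slow kernel} has the form $R^{-2}k(z/R)$, where $k$ ranges over a bounded set of Schwartz functions with spectrum in a fixed disk. A \textit{wide multiplier} has the form $m(\xi/R)$, with $m$ in a bounded subset of $C_c^\infty$. A kernel $k$ has \textit{size $A$} if $\int|k|(1+|z|)^j\le C_jn^{C_j}A$ for all $j$.

Fix a radial weight $w$ of integral one, with spectrum in $|\xi|\le1/R$, such that
\[
w\asymp R^{-2}(1+|z|/R)^{-100},\qquad |\nabla^jw|\le C_jR^{-j}w.
\]
Put $\|g\|^2=\int w|g|^2$ and $K=\int wY$. Every multiplier with $|\nabla^jm|\le C_jR^j$ is bounded for this norm. Moving the base point to $z$ changes the norm by at most the factor $C(1+|z|/R)^{50}$, and such factors are harmless against Schwartz kernels.

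\section{General theory of the symbol}
In this section we define the symbol and the defect of a curve, and show that the flat calculus holds up to errors which are negligible compared with the defect.

\subsection{The symbol}
Let $\eta_0$ be a radial cutoff, equal to $1$ near $0$ and supported in the unit disk. Put $U=\eta_0(\D)X$, and define $\psi$ by applying the multiplier $-(1-\eta_0)/\pi|\xi|^2$ to $X$. Then $\psi$ is bounded and $\Delta\psi=4\pi(X-U)$. Put $B=e^{\psi+c_*}$, where the constant $c_*$ is chosen so that $\E B=1$. Thus
\begin{equation}\label{XB}
X=U+\tfrac1{4\pi}\Delta\log B .
\end{equation}

The vector $\tilde v=\sqrt B\,F/|F|$ is a bounded holomorphic section of $L\otimes\C^n$, where $L$ is a Hermitian line bundle with curvature density $1+U$. All its covariant derivatives are bounded. Let $V(x,\zeta)$ be the inner product of $\tilde v(x+\zeta/2)$ and $\tilde v(x-\zeta/2)$, compared by parallel transport along the segment. This field is stationary in $x$, and $V(\cdot,0)=B$. The Cauchy--Riemann equations at the two endpoints give
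\begin{equation}\label{pde}
\nabla_\zeta V=\pi(\D-\zeta)V+\Xi V .
\end{equation}
The vector $\Xi$ comes from the variation of parallel transport. It is the integral of $U$ over the segment against a measure of mass at most $C|\zeta|$. If $U=0$, then $V$ is the function \eqref{amb}.

We define the \textit{symbol} by
\begin{equation}\label{defa}
a=\int\gamma(\D-\zeta)V(\cdot,\zeta)\,d\zeta .
\end{equation}
It is a real stationary distribution, and $|m(\D)a|\le n^C$ for the compactly supported multipliers used below. Let $\sigma$ be the spectral measure of $a-1$.

A \textit{$U$-term} is a finite sum of integrals, against kernels of some size, of products containing one factor $U(z)$. The other factors are values of $V$, values of $U$, or holonomies of $U$ around triangles. We have
\begin{equation}\label{flat}
V(\cdot,\zeta)=\gamma(\D-\zeta)a+r(\cdot,\zeta),
\end{equation}
where $r$ is a $U$-term of size $(1+|\zeta|)^C$. Indeed, $V\mapsto\gamma(\D-\zeta)a$ is the Bergman projection $P$ of the Fock space, applied at both endpoints. The operator $1-P$ is the flat $\bar\partial$ operator followed by a kernel of modulus $e^{-\pi|z-z'|^2/2}/\pi|z-z'|$, and \eqref{pde} gives the claim.

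Write $\tilde v$ in the gauge defined by parallel transport from the origin, and put $v=P\tilde v$. This Fock vector is the \textit{flat model}. Its symbol $a^v$ is given by \eqref{defa} with $V$ multiplied by a holonomy. So $m(\D)(a^v-a)$ is also a $U$-term.

\subsection{Charts and the defect}
Fix a small constant $s_0<10^{-3}$, to be chosen in Proposition \ref{LP}. Let $0\le\eta\le1$ be a radial wide cutoff, equal to $1$ for $|s|\le s_0$ and supported in $|s|\le2s_0$. Put
\[
b=\eta(\D)a,\qquad a_{\rm in}=\bigl((1-\eta)1_{s<0}\bigr)(\D)(a-1).
\]
Choose measurably a chart $\theta$ minimizing $\|b-b_\theta\|$, and define the chart $\theta_x$ at $x$ by translation. Then rotate everything by an independent uniform angle. We may thus assume invariance under all rigid motions.

Let $V_\theta$ be the function \eqref{amb} of the theta curve, and put
\begin{gather*}
d=\|b-b_\theta\|,\qquad d_1=\max_j\|\Op(e_j)v-v\|,\\
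d_2^2=\int(1+|\zeta|/R)^{-300}\,\|(V-V_\theta)(\cdot,\zeta)\|^2\,d\zeta,\\
S=\int w|Y-Y_\theta|+\E\int w|Y-Y_\theta|,\\
\dev=d^2+d_1^2+d_2^2+\min(S,S^2),\qquad \cD=\E\dev .
\end{gather*}
Our goal is $\cD=0$. A number is \textit{negligible} if it is $O(n^{-j}\cD)$ for every $j$, and $\cO$ denotes any such number. The event $K>e^R$ has negligible probability. Since $\psi$ is the convolution of $X$ with an integrable kernel, and $\E B=1$ is the mean of $B_\theta$,
\begin{equation}\label{small}
\int w\,(|U|+|B-B_\theta|)\le n^CqS .
\end{equation}

Let $d_0(x)$ be the least root mean square distance from $b$ to a pattern $b_{\theta'}$ on the disk of radius $3R$ about $x$. Let $\dist(\theta_0,\theta_x)$ be the root mean square difference of the two patterns on that disk. If two patterns differ by $\varepsilon\ll1$ on a disk of radius $R$, their lattices differ by a rotation $O(\varepsilon/n)$. They then differ by $O(\varepsilon r)$ at distance $rR$. Comparing charts along a chain of disks gives
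\begin{equation}\label{chain}
\E d^2\le C\,\E d_0^2,\qquad \E\dist(\theta_0,\theta_x)^2\le C(1+|x|/R)^4\,\E d^2 .
\end{equation}

\begin{lemma}\label{Uterm}
Let $Z$ be $U$ or $\eta_0(\D)(B-1)$. Suppose that $k(\theta,z)$ and its derivatives in $\theta$ have size $q^{-9/10}$. Then $\E\int k(\theta,z)Z(z)\,dz$ is negligible. The mean of a $U$-term of size $q^{-9/10}$ is negligible.
\end{lemma}

\begin{proof}
By \eqref{small} and \eqref{chain}, replacing $\theta=\theta_0$ by $\theta_z$ causes a negligible error. By stationarity there remains $\E[Z\bar k(\theta)]$, where $\bar k$ is a smooth function on the space of charts. A convolution with spectrum in $|\xi|\le2$ leaves $Z$ unchanged. Repeating the argument with this convolution replaces $\bar k$ by its average over $z_\theta$, because functions of $z_\theta$ have spectrum in $\Lambda_\theta$. Rotation invariance then replaces $\bar k$ by a constant, and $\E Z=0$.

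In a $U$-term, replace the other factors by their values for the theta curve. The error is at most $n^Cq^{1/10}S\min(1,d_2+qS)$, which has negligible mean.
\end{proof}

In particular $\E a=1+\cO$, by \eqref{flat} at $\zeta=0$. On frequencies with $y\le-1$ the same formula reads $a-1=\gamma(\D)^{-1}(B-B_\theta-r)$. By \eqref{small}, the part of $a-1$ with $y\le-k$ is at most $n^C\min(1,e^{-k}S)$. Hence
\begin{equation}\label{deep}
\sigma(y\le-k)\le n^Ce^{-k}\cD\qquad(1\le k\le\nu).
\end{equation}
For a sufficiently large fixed $C_0$, put
\[
J=n^{C_0}\int(1+|z|/R)^{-50}\bigl(|U|^2+|a_{\rm in}|^2\bigr).
\]
Then $\E J$ is negligible, and so is the probability that $J>1$.

\subsection{A Bessel inequality}
\begin{lemma}\label{bessel}
Let $g$ have spectrum in $|\xi|\le2R$, with $|g|\le n^C$, and let $m$ be a wide multiplier. Then
\begin{align*}
\|\Op(g)v\|^2&\le C\|g\|^2+J,\\
\|m(\D)(g\star a)\|^2&\le C\|\Op(g)v\|^2+J,\\
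\|g\star m(\D)a\|^2+\|m(\D)a\star g\|^2&\le C\|g\|^2+CJ .
\end{align*}
In particular $\|b\|^2\le C+CJ$.
\end{lemma}

\begin{proof}
Split $g$ into boundedly many pieces with spectra of diameter at most $R/2$. For such a piece, only the part of $a^v$ with $|\xi|\le0.6R$ contributes to the integral of \eqref{weyl} against $w$. The constant $1$ contributes at most $C\|g\|^2$. The rest comes from $a_{\rm in}$ and $U$, and contributes at most $\|g\|^2+J$. This is the first inequality.

For the second, put $g'=m(\D)(g\star a^v)$ and $g''=\bar m(\D)(wg')$. Then
\[
\|g'\|^2=\int\langle\Op(g)v,\Op(g'')v\rangle .
\]
Apply the Cauchy--Schwarz inequality with the weights $w$ and $1/w$, and bound the second factor as in the first paragraph. Finally, $m(\D)a$ is an average of translates of $a$ against a kernel of bounded mass. The third inequality follows from the first two, applied to these translates.
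\end{proof}

\subsection{The first variation}
The following lemma is what makes our result exact. Linear expressions in the deviation from the theta curve have means which are quadratic in that deviation.

\begin{lemma}\label{first}
Let $k$ be a complex slow kernel and $0\ne\lambda\in\Lambda$. Put
\[
\ell=\sum_g\Re\int k(g^{-1}z)\,u_{g\lambda}(z)\,dz,\qquad u_\lambda=\overline{e^\theta_\lambda}\,(a-a_\theta),
\]
where $g$ runs over the six rotations taking $\Lambda$ to $\Lambda_\theta$. Then
\[
|\E\ell|\le C(|\lambda|/R)^C\bigl(\E(d^2+d_1^2)+\cO\bigr).
\]
\end{lemma}

\begin{proof}
Write $\equiv$ for equality after integration against slow kernels, up to errors bounded by $d_1^2$ and terms covered by Lemma \ref{Uterm}. Polynomial factors in $|\lambda|/R$ are allowed. Expand
\[
\langle\Op(e^\theta_{-\lambda})v-v,\ \Op(e^\theta_{\lambda'})v-v\rangle\equiv0
\]
by \eqref{weyl}. Since $u_0\equiv0$, we obtain
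\begin{equation}\label{cocycle}
u_{\lambda+\lambda'}(z)\equiv u_\lambda(z+\lambda'/2)+u_{\lambda'}(z-\lambda/2).
\end{equation}
The case $\lambda'=-\lambda$ gives $\Re u_\lambda\equiv0$. Put $\vartheta_\lambda=\Im u_\lambda=-\vartheta_{-\lambda}$. Repeated use of \eqref{cocycle} reduces $\ell$ to
\[
\sum_g\int k(g^{-1}z)\,\vartheta_{gR}(z)\,dz
\]
with a real odd kernel $k$.

Two functionals of this form are null. First, exchange $\lambda_0$ and $\lambda_1$ in \eqref{cocycle}, subtract, and integrate against a radial kernel. After summing over $g$, we get a functional $\equiv0$ whose kernel has a nonzero first moment in the imaginary direction. Second, the chart minimizes $\|b-b_\theta\|$. The derivative under rotation therefore vanishes, and this is the functional with kernel $w(z)\Re z$.

Subtracting multiples of these, we may assume that all moments of $k$ of order at most two vanish. As $k$ is band-limited, we can write
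\[
\ell=\sum_g\sum_{|\alpha|=2}\int k_\alpha(g^{-1}x)\,\phi^{\theta}_{g,\alpha}(x)\,dx,\qquad \int k_\alpha=0 .
\]
Here $\phi^\theta_{g,\alpha}$ is a second derivative of $\vartheta_{gR}$, smoothed by a slow kernel, and $k_\alpha$ decays at least like $|x/R|^{-90}$.

An infinitesimal motion of the chart changes $\vartheta_\lambda$ by an affine function, up to a term linear in $b-b_\theta$. So we may replace $\theta_0$ by $\theta_x$ in the integrand at $x$. By \eqref{chain}, the mean error is at most $C\,\E d^2$. After this replacement the mean is zero, by stationarity and $\int k_\alpha=0$.
\end{proof}

\subsection{The energy density in terms of the symbol}
Let $\eta_1$ be a radial cutoff, equal to $0$ for $|\xi|\le R/2$ and to $1$ for $|\xi|\ge0.6R$. Let $\tilde\eta$ equal $1$ for $s\le0$ and $\eta$ for $s\ge0$. Put
\[
h=\bigl((1+s)e^{-y}\eta_1\tilde\eta\bigr)(\D)a,\qquad \cN=\eta_1(\D)Y-h .
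\]
For the theta curve, $\cN_\theta=Y_\theta-\kappa-b_\theta$. On the honeycomb this function equals $3-\kappa$ and has zero gradient.

\begin{lemma}\label{energy}
On the event $K\le e^R$ we have, for each $j$,
\[
|\nabla^j\cN|\le q^c(1+|z|)^C,\qquad |\nabla^j(\cN-\cN_\theta)|\le q^c\sqrt\dev\,(1+|z|)^C.
\]
For a radial slow kernel $\chi$, the expectation of $\int\chi(\cN-\cN_\theta)\,d\mu_\theta$ over this event is negligible.
\end{lemma}

\begin{proof}
Divide the region $|\xi|\ge R/2$ into boundedly many narrow sectors. For each sector take $\zeta$ on its axis with $|\zeta|=R/2$. On that sector, Duhamel's formula for \eqref{pde} gives
\[
B=\frac{\gamma(\D)}{\gamma(\D-\zeta)}V(\cdot,\zeta)-\int_0^1\frac{\gamma(\D)}{\gamma(\D-t\zeta)}\bigl[(\zeta\cdot\Xi)V(\cdot,t\zeta)\bigr]dt .
\]
All these ratios are at most $1$. The first is at most $q^{1/5}$ and decays exponentially.

Substitute \eqref{flat}. The product of $\Xi$ at frequency $\xi'$ with $a$ at frequency $\xi$ receives the multiplier $\gamma(\xi)e^{-\pi t\zeta\cdot\xi'}$. Since $|\xi'|\le1$, this is at most $e^{CR}\gamma(\xi)$. The product of $\Xi$ and $r$ is quadratic in $U$. Thus, at frequencies $|\xi|\ge R/2$,
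\begin{equation}\label{Ba}
B=\gamma(\D)a+(\text{a $U$-term of size }q^{1/6})+(\text{a term quadratic in }U).
\end{equation}
The last term has size $1$. The same holds for derivatives, since $U$ and $V$ have bounded derivatives.

On our event $S\le Ce^R$. By \eqref{small} and \eqref{Ba}, the function $B-B_\theta$ and its derivatives are at most $n^Cq(S+d_2)(1+|z|)^C$. Now use \eqref{XB} and
\[
\log B-\log B_\theta=(B-B_\theta)+(B_\theta^{-1}-1)(B-B_\theta)+O(|B-B_\theta|^2).
\]
The multiplier of $-\Delta\gamma(\D)/4\pi\tau$ is $(1+s)e^{-y}$. It follows that $\cN-\cN_\theta$ is the sum of four kinds of terms:
\begin{itemize}
\item terms linear in $a-a_\theta$, with coefficients $O(q^c)$ that decay like a Gaussian in the frequency;
\item terms of size $1$ linear in the low frequency part of $B-B_\theta$;
\item $U$-terms of size $q^{-9/10}$;
\item errors $O(q^c\dev(1+|z|)^C)$.
\end{itemize}
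This proves the two bounds. The measure $\chi\mu_\theta$ has spectrum within $C/R$ of $\Lambda_\theta$ and has sixfold symmetry. So Lemmas \ref{Uterm} and \ref{first} apply to the linear terms, and give the last assertion.
\end{proof}

\section{Linear programming bounds}
In this section we use the fact that the curve lies in a space of dimension $n$. The following results are rescaled so that the lattice is $\mathbb Z[\omega]$.

\begin{fact}\label{magic}
There are real radial Schwartz functions $\phi_0$ and $\phi_k$ $(k\ge4)$ with nonnegative Fourier transforms and the following properties.

(a) [O1] We have $\frac2{\sqrt3}\hat\phi_0(0)=\phi_0(0)>0$ and $\phi_0\le0$ for $|x|\ge1$. The zero at $|x|=1$ is simple, and there is no zero with $1<|x|<\sqrt2$.

(b) [O2] We have $\phi_k\le e^{-k(|x|^2-1)}$ and
\[
\tfrac2{\sqrt3}\hat\phi_k(0)-\phi_k(0)=\sum_{0\ne\lambda\in\mathbb Z[\omega]}e^{-k(|\lambda|^2-1)} .
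\]

Moreover $|\phi_k|+|\hat\phi_k|\le C(1+k)e^{-c|x|^2}$.
\end{fact}

The decay follows from the construction in those papers. The functions are a fixed Gaussian times cardinal series, whose coefficient lists are bounded in $\ell^1$ uniformly in the parameter. Gaussian decay of both $\phi_k$ and $\hat\phi_k$ implies Gaussian decay of their derivatives.

\begin{lemma}\label{delsarte}
For $\phi=\phi_0$ and for $\phi=\phi_k$ with $k=\log^2n$,
\[
\int\phi(\xi/R)\,d\sigma\ge\tfrac2{\sqrt3}\hat\phi(0)-\phi(0)+\cO .
\]
\end{lemma}

\begin{proof}
Put $P_z=\tilde v(z)\tilde v(z)^*$. The Hilbert--Schmidt product of the traceless parts of $P_z$ and $P_{z'}$ is $|V|^2-B(z)B(z')/n$. Since $\E B=1$, the function $\E|V(0,\zeta)|^2-1/n$ is positive definite.

Define $\Phi$ by $\Phi*\gamma^2=\phi(\cdot/R)$. For large $n$, Gaussian decay shows that $\Phi$ has size $1$. Also $\hat\Phi\ge0$. Hence
\[
\int\Phi(\zeta)\,\E|V(0,\zeta)|^2\,d\zeta\ge R^2\hat\phi(0)/n .
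\]
By \eqref{flat} and Lemma \ref{Uterm}, the left side equals $\phi(0)+\int\phi(\xi/R)\,d\sigma+\cO$.
\end{proof}

Put $\Omega(y)=y^2/\sqrt{1+y^2}$, and define
\begin{gather*}
m_1=\int\eta^2d\sigma,\qquad I=-\int y\,\eta^2d\sigma,\qquad \Theta=\int\Omega(y)\,\eta^2d\sigma,\\
G=\int_{0\le s\le0.9}(1-\eta^2)\,d\sigma,\qquad \cE=|I|+\Theta+\nu G .
\end{gather*}
Note that
\begin{equation}\label{off}
\int_{s\le0.9}s^2\,d\sigma\le C\cE/n+\cO .
\end{equation}

\begin{proposition}\label{LP}
If $s_0$ is small enough, then
\[
I+\tfrac14\Theta\ge c\,\cE+\cO,\qquad m_1\ge6-n^{-1/2}\cE+\cO .
\]
\end{proposition}

\begin{proof}
Near $s=0$ we have $\phi_0(\xi/R)=-c_1s+O(s^2)$ with $c_1>0$. On the support of $\eta$ we have $\nu s^2\le3s_0\Omega(y)$. The region $s\le-s_0$ is negligible by \eqref{deep}. So Lemma \ref{delsarte} gives $I\ge c\nu G-Cs_0\Theta+\cO$. Choose $s_0$ with $Cs_0\le1/8$. The first inequality follows.

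Next take $k=\log^2n$ and use $\phi_k(\xi/R)\le e^{-ks}$. The region $y\le-\log^3n$ is negligible by \eqref{deep}. On the rest of the support of $\eta$,
\[
e^{-ks}\le1-ky/\nu+Ck\,\Omega(y)/\nu .
\]
The region $s_0\le s\le0.9$ contributes $O(\cE/n)$.

For the far region, write a smooth truncation of $e^{-ks}$ to $s\ge0.8$ as $m^2$. Expand $\E\int\chi|m(\D)a|^2$ around $a_\theta$, where $\chi$ is a radial slow kernel of integral one. The constant term is the sum of $e^{-ks}$ over $\Lambda$ beyond the first shell. The other terms carry the factor $e^{-ck}$. The quadratic one is therefore negligible, and so is the linear one, by Lemma \ref{first}. Hence $m_1+Ck\cE/\nu\ge6+\cO$.
\end{proof}

\section{Crystallization}
In this section we show that $b$ is close to a hexagonal pattern.

\subsection{An equation for the first shell}
Let $\eta_2$ be a radial wide cutoff, equal to $1$ for $|s|\le0.08$ and supported in $|s|\le0.1$. Suppose that $g,g'$ have spectrum in the support of $\eta$. In $\eta_2(\D)(g\star g')$, the frequency of $g$ makes an angle $\pm60^\circ$ with the resulting frequency, with an error of less than $2^\circ$. Let $g\diamond g'$ be the part where this angle is positive. Then $\eta_2(\D)(b\star b)=2\Re(b\diamond b)$.

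Let $\eta_3$ be a radial wide cutoff, equal to $1$ near $0$ and supported in $|\xi|\le R/10$. Put
\[
Q=\|b\diamond b-b\|+\|\eta_3(\D)(b\star b)-6\|+\sqrt J .
\]

Let $\varphi_0$ be a smooth function of the angle which increases from $0$ to $1$ on $[-1^\circ,1^\circ]$. Choose it so that $\varphi_1=\sqrt{\varphi_0(1-\varphi_0)}$ is smooth. Put
\[
\varphi=\varphi_0-\varphi_0(\cdot-60^\circ),\qquad \varphi'=\varphi_1-\varphi_1(\cdot-60^\circ).
\]
Regard their translates by an angle $\alpha$ as multipliers, and set
\[
Z_\alpha=1-\varphi(\cdot-\alpha)b,\qquad Z'_\alpha=\varphi'(\cdot-\alpha)b .
\]

\begin{proposition}\label{equation}
$\E Q^2+\E\|\Op(Z_\alpha)v\|^2\le Cn^{-1/2}\cE+\cO$.
\end{proposition}

\begin{proof}
Put $\mathcal A=\E|\Op(Z_\alpha)v(0)|^2$. By rotation invariance it does not depend on $\alpha$. Changing the base point of the flat model gives $\E\|\Op(Z_\alpha)v\|^2\le C\mathcal A+\cO$.

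\textit{Step 1.} By Lemma \ref{bessel}, every wide part of $Z_\alpha\star a$ has mean square at most $C\mathcal A+\cO$. In each product below, only frequencies of $a$ with $s\le0.9$ occur. By \eqref{off} we may there replace $a$ by $1+b$.

Add $\eta_3(\D)(Z_\alpha\star a)$ over six angles $60^\circ$ apart. The six multipliers add up to one, so we obtain $6-\eta_3(\D)(b\star b)$.

Next, $Z_{\alpha+1^\circ}-Z_\alpha=b_\alpha-b_{\alpha+60^\circ}$, where $b_\alpha$ is the part of $b$ in a sector of opening $3^\circ$ around $\alpha$. Over integer degrees, $\sum b_\alpha=b$. Cut $(b_\alpha-b_{\alpha+60^\circ})\star a$ off by $\eta_2$ and by an angular cutoff which equals $1$ within $5^\circ$ of $\alpha$ and vanishes beyond $10^\circ$. We obtain $b_\alpha-b_{\alpha+60^\circ}\diamond b$. Summing over $\alpha$, we conclude that
\begin{equation}\label{QA}
\E Q^2\le C\mathcal A+C\cE/n+\cO .
\end{equation}

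\textit{Step 2.} By \eqref{weyl} and Lemma \ref{Uterm},
\[
\mathcal A\le\E\bigl[a\,(\bar Z_\alpha\star Z_\alpha+\bar Z'_\alpha\star Z'_\alpha)\bigr]+\cO .
\]
Average this over $\alpha$. Let $\Psi$ be the sum of the normalized autocorrelations of $\varphi$ and $\varphi'$. It is even and supported in $[-62^\circ,62^\circ]$, and
\[
\Psi(0)=\tfrac16,\qquad \Psi(60^\circ)=0 .
\]
Since $\varphi$ has average $1/6$, we get
\begin{equation}\label{tri}
\mathcal A\le1-\tfrac13m_1+\tfrac16m_1+\mathcal T+C\cE/n+\cO .
\end{equation}
Here $\mathcal T$ is the mean of the twisted product of $b$, $b$ and $a-1$, with a weight. The three frequencies form a triangle, and the weight is $\Psi$ of the angle between the first two sides.

Consider first the part of $\mathcal T$ with third factor $a_{\rm in}$. For the theta curve, the expression multiplying $a_{\rm in}$ is a constant independent of the chart. This part is therefore at most $n^C(|\E a_{\rm in}|+\sqrt{\E a_{\rm in}^2\cdot\cD})$, which is negligible.

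In the remaining part, the weight is a smooth function of the values $s_1,s_2,s_3$ of $s$ on the three sides. It vanishes at the origin and for $s_3\ge0.07$. Write it as
\[
\sum_if_i(s_i)+\sum_{i<j}s_is_jf_{ij}(s_1,s_2,s_3),\qquad f_i(0)=0 .
\]
Expand each $f_{ij}$ in a Fourier series. By Lemma \ref{bessel} and \eqref{off}, the mixed terms are $O(\cE/n)+\cO$. Up to the same error, each other term has the form $\E[f(\D)a\cdot(b\star b)]$. Here $f$ is radial, vanishes at $s=0$, and is supported where $\eta_2=1$. Such a term equals
\[
2\int f\eta\,d\sigma+O\Bigl(\sqrt{(\cE/n+\cO)\,\E Q^2}\Bigr),
\]
and the integral is $O(\cE/n)+\cO$ by the definition of $I$.

Now combine \eqref{tri}, \eqref{QA} and the lower bound for $m_1$.
\end{proof}

\subsection{Counting triangles}
Use a smooth partition of unity in frequency to write $b=\sum b_\xi$. Here $\xi\in R^{-1}\mathbb Z^2$, and $b_\xi$ has spectrum within $C/R$ of $\xi$. Put
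\[
t=\|y(1+y^2)^{-1/4}(\D)b\|,\qquad\text{so that}\qquad \E t^2=\Theta .
\]

\begin{lemma}\label{count}
Suppose that $J\le1$ and $2\le T\le\log^{10}n$. Let $\Sigma$ be a set of indices with $|y(\xi)|\le T$. Then
\[
\sum_\Sigma|b_\xi(0)|^2\le T^CP\max_\Sigma|b_\xi(0)|+CQ^2+Ct^2/T
\]
with $P=1$. If $\Sigma$ has distance at least $T^{C_1}/R$ from the first shell of $\Lambda_\theta$, for a suitable constant $C_1$, then we may take $P=d^2$.
\end{lemma}

\begin{proof}
Let $b^1$ and $b^2$ be smooth truncations of $b$ to $|y|\lesssim T$ and $|y|\lesssim T'$, where $T'$ is a large power of $T$. We have $\|b-b^1\|^2\le Ct^2/T$ and $\|b-b^2\|^2\le Ct^2/T'$. Write
\[
b=b^1\diamond b^2+(b-b^1)\diamond b+b^1\diamond(b-b^2)+(b-b\diamond b).
\]
We use two elementary bounds. First, $\sum_\xi|g_\xi(0)|^2\le C\|g\|^2$. Second, the twisted product of two pieces is at most $C\|g_\xi\|\,\|g'_{\xi'}\|$ at the origin.

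The second and fourth terms have norm at most $C(t/\sqrt T+Q)$, by Lemma \ref{bessel}. In the third term, the resulting frequency $\xi\in\Sigma$ and the frequency $\xi'$ of $b^1$ lie on thin arcs which are transversal. So at most $T^C$ pairs have a given difference $\xi-\xi'$. By the Cauchy--Schwarz inequality, the sum of squares over $\Sigma$ is at most $T^C\|b\|^2\|b-b^2\|^2$. This is at most $Ct^2/T$ if $T'$ is a large enough power.

In the first term all three sides of the triangle have length $R+O(T'/R)$. Hence the two factors have frequencies within $CT'/R$ of $e^{\pm\pi i/3}\xi$. Each piece of $b$ thus occurs for at most $T^C$ indices $\xi$, and
\[
\sum_\Sigma|(b^1\diamond b^2)_\xi(0)|\le T^C\|b\|^2.
\]
If $\Sigma$ is far from the first shell, then only pieces of $b-b_\theta$ occur, and $\|b\|^2$ may be replaced by $d^2$. Multiply the decomposition by $\overline{b_\xi(0)}$ and sum over $\Sigma$.
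\end{proof}

\subsection{Rigidity}
\begin{lemma}\label{compact}
Consider a sequence of curves with $n\to\infty$, $Q\to0$ and $t$ bounded. Along a subsequence there are regular hexagons $\{\lambda_j\}$ of radius $R$ and fixed functions $u_j$ with $|u_j|=1$ such that
\[
b(Rz)-\sum_ju_j(z)e_{\lambda_j}(Rz)\to0\quad\text{in }L^2_{\rm loc}.
\]
If $t\to0$, then $d\to0$.
\end{lemma}

\begin{proof}
The second term of $Q$ shows that $b$ has mean square at least $c$ on a disk of radius $CR$. Apply Lemma \ref{count} with $T$ large and fixed, at a suitable point of this disk. We find a piece $b_\xi$ with $y(\xi)$ bounded which does not tend to zero.

Take $\lambda_0$ in the direction of $\xi$. After rotations we may assume that $\hat\lambda_j=\lambda_j/R$ is constant. Let $u_j$ be the weak limit of $(\bar e_{\lambda_j}b)(Rz)$. Then $u_0\ne0$ and $u_{j+3}=\bar u_j$. Since $t$ is bounded, $u_j$ is locally in $H^{1/2}$ on almost every line of direction $i\hat\lambda_j$.

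Test the equation $b\diamond b-b\to0$ at frequencies within $O(1/R)$ of $\lambda_j$. Use the decomposition in the proof of Lemma \ref{count}. The first term involves only bounded windows around $\lambda_{j\pm1}$, so it converges. Letting $T\to\infty$ afterwards, we obtain
\begin{equation}\label{limit}
u_j(z)=u_{j+1}(z+\hat\lambda_{j-1}/2)\,u_{j-1}(z-\hat\lambda_{j+1}/2).
\end{equation}
No sign appears, because $n$ is even.

The equations for $j=0,2,4$ involve the same three values. They show that each of the three moduli is the product of the other two. So the moduli are all $0$ or all $1$, and each $|u_j|$ is a translate of one indicator function. An indicator function in $H^{1/2}_{\rm loc}(\mathbb R)$ is constant [BBM]. Applying this in two directions gives $|u_j|=1$.

Let $\chi>0$ be a slow kernel of integral one. Then $\int\bar b\,(\chi\star b)=\int\chi\,(b\star b)\to6$. The operator $\chi\star$ has the positive symbol $\chi(z+\xi/2)$. In the variables $z/R$ and $\xi/R$ it is semiclassical, with parameter of order $1/n$. The defect measure of $b$ (see [Z]) is the sum of $\sum_jdz\otimes\delta_{\hat\lambda_j}$ and the defect measure of the remainder. The first part already accounts for the limit $6$. So the second part vanishes, and the convergence is strong.

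If $t\to0$, then $u_j$ is a function of $\hat\lambda_j\cdot z$ alone. Now \eqref{limit} is Pexider's equation. Its solutions are $u_j=c_je^{i\alpha\hat\lambda_j\cdot z}$ with $\alpha$ real and $c_j=c_{j+1}c_{j-1}$. These come from charts rotated by an angle $O(1/n)$. The tail of the weight is controlled by Lemma \ref{bessel}, so $d\to0$.
\end{proof}

\begin{proposition}\label{rigid}
$\E(d^2+d_1^2)\le C\cE+\cO$.
\end{proposition}

\begin{proof}
We claim that for every $\varepsilon>0$ there is $C_\varepsilon$ such that, for large $n$,
\[
d_0\le\varepsilon d+C_\varepsilon(t+Q).
\]
Otherwise there is a sequence with $d_0>\varepsilon d$ and $t+Q=o(d)$. Since $d\le C+CQ$, we have $t+Q\to0$, and Lemma \ref{compact} gives $d\to0$.

Fix $T$. The part of $b$ with $|y|\ge T$ has norm $o(d)$. By Lemma \ref{count} with $P=d^2$, so does the part with $|y|\le T$ which is far from the first shell, on every disk of radius $O(R)$. What remains is band-limited in the variable $z/R$ after division by the $e_j$. So along a subsequence $(b-b_\theta)/d-\sum v_je_j\to0$ locally in $L^2$, for some functions $v_j$ of $z/R$.

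Since $t=o(d)$, each $v_j$ depends only on $\hat\lambda_j\cdot z$. Since $Q=o(d)$,
\[
v_j(z)=v_{j+1}(z+\hat\lambda_{j-1}/2)+v_{j-1}(z-\hat\lambda_{j+1}/2).
\]
Together with $v_{j+3}=\bar v_j$, this forces $v_j=i(\alpha\hat\lambda_j\cdot z+\beta_j)$, with real constants satisfying $\beta_j=\beta_{j+1}+\beta_{j-1}$. This is an infinitesimal motion of the chart. Hence $d_0=o(d)$, a contradiction.

The claim, \eqref{chain} and Proposition \ref{equation} give the bound for $\E d^2$. For each $j$, some multiple $\alpha$ of $10^\circ$ satisfies $\varphi(\cdot-\alpha)b_\theta=e_j$. Lemma \ref{bessel} then gives
\[
\|\Op(e_j)v-v\|\le\|\Op(Z_\alpha)v\|+Cd+\sqrt J .
\]
Apply Proposition \ref{equation} again.
\end{proof}

We need a finer statement on smaller windows. Shrink a fixed positive radial slow kernel by a large factor $L$, keeping its integral equal to one. Call the result $\Gamma^0$, and put $\Gamma=\gamma(\D)\Gamma^0\ge0$. For a regular hexagon $\{\lambda_j\}$ of radius $R$, put
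\[
\iota=\Bigl\|b-\sum_j\hat\Gamma(\D-\lambda_j)b\Bigr\|' ,
\]
where $\|\cdot\|'$ is defined like $\|\cdot\|$, with the exponent $300$ in place of $100$. Given $\delta>0$, we use the first shell of $\Lambda_\theta$ if $d\le\delta$, and a hexagon minimizing $\iota$ if $d>\delta$.

\begin{proposition}\label{fine}
For every $\varepsilon>0$ there is $\delta>0$ such that, for all large $L$ and then all large $n$,
\[
\E[\iota\,d;\ d\le\delta]+\E[\iota;\ d>\delta]\le\varepsilon\cE+\cO .
\]
\end{proposition}

\begin{proof}
We may assume $J\le1$. If $d\le\delta$, separate the frequencies with $|y|\ge T$, those within $T^{C_1}/R$ of the first shell, and the others. Apply Lemma \ref{count} to the last class, at every base point. This gives
\[
\iota\le C\bigl(t/\sqrt T+T^Cd/L+T^Cd^{3/2}+Q\bigr).
\]
Choose $T$, then $\delta$, then $L$, and use Propositions \ref{equation} and \ref{rigid}.

Now let $d>\delta$, an event of probability at most $C\cE/\delta^2+\cO$. Fix $t_1$ and $\varepsilon'$. By Lemma \ref{compact} there is $\delta'>0$ such that $t\le t_1$ and $Q\le\delta'$ imply $\iota\le\varepsilon'$, for large $L$ and $n$. Always $\iota\le C$. The events $t>t_1$ and $Q>\delta'$ have probabilities at most $\cE/t_1^2$ and $o(1)\cE+\cO$. Take $t_1$ large and $\varepsilon'$ small.
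\end{proof}

\section{The bound on the derivative}
In this section we use the inequality $Y\ge0$. We test it first on the honeycomb of the chart, and then on a honeycomb adapted to the curve.

\subsection{The rigid test}
Let $\chi$ be a positive radial slow kernel of integral one. Any bounded family of slow kernels is dominated by a multiple of one such kernel. We choose $\chi$ to dominate $|k|+R|\nabla k|$ for the kernels $k$ used in Section 6.2. Put
\[
A=\int\chi Y\,d\mu_\theta\ge0 .
\]

\begin{lemma}\label{excess}
For every sufficiently large constant $K_0$,
\[
\E[A;\ K\le e^R]+\E[K;\ K>K_0]\le C\cE+\cO .
\]
\end{lemma}

\begin{proof}
Put $\ell=\frac12\int\chi\,b_\theta(h-b_\theta)$. Then $|\ell|\le C(1+\sqrt J)$. By Lemma \ref{first} and Proposition \ref{rigid}, $|\E\ell|\le C\cE+\cO$. Expanding $\mu_\theta$ in its Fourier series gives
\[
A=\chi*Y-\kappa-\ell+\int\chi(\cN-\cN_\theta)\,d\mu_\theta .
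\]
Since $\E(\chi*Y)=\kappa$, Lemma \ref{energy} yields
\[
\E[A;\ K\le e^R]+\E[\chi*Y;\ K>e^R]\le C\cE+\cO .
\]
If $K\le e^R$ and $J\le1$, then $A\ge\chi*Y-C$. Hence $\E(\chi*Y-C)_+\le C\cE+\cO$. Finally, $K\le C\,w*\chi*Y$.
\end{proof}

\begin{lemma}\label{sample}
Suppose that $K\le K_0$, and let $k$ be a slow kernel dominated as above. Then for every $\xi$,
\[
\Bigl|\int k\,\bar e_\xi\,(Y-Y_\theta)\Bigr|\le C(\sqrt A+d)+q^c\sqrt\dev .
\]
\end{lemma}

\begin{proof}
Translate so that $z_\theta=0$. Take $\xi$ in the Voronoi cell of $\Lambda_\theta$, and let $f_\lambda$ be the integral at $\xi+\lambda$. Beyond the first shell we have $|\xi+\lambda|\ge1.15R$. So Lemma \ref{energy} bounds these $f_\lambda$ by $q^c\sqrt\dev$, with rapid decay in $\lambda$.

At a point $x$ of the honeycomb, $Y_\theta$ and $\nabla Y_\theta$ vanish. Since $Y\ge0$,
\[
|\nabla Y(x)|^2\le C\,Y(x)\sup_{|z-x|\le1/R}\bigl(R^2Y+|\nabla^2Y|\bigr).
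\]
By Lemma \ref{energy} and Bernstein's inequality, the $\chi$-average of the supremum is at most $CR^2$. Apply Poisson summation to $k\bar e_\xi(Y-Y_\theta)$ and to its gradient, on each of the two lattices forming the honeycomb. Write $f_j=f_{\lambda_j}$, and let $f_*$ be the coefficient for $\lambda=0$. We find that the six quantities
\[
f_*+\sum_j\omega^{\pm(-1)^j}f_j,\qquad \sum_j\omega^{\pm(-1)^j}\hat\lambda_jf_j,\qquad \sum_j\omega^{\pm(-1)^j}\overline{\hat\lambda_j}f_j
\]
are at most $C\sqrt A+q^c\sqrt\dev$.

Take the discrete Fourier transforms over even $j$ and over odd $j$. They show that these six forms vanish exactly when $f_j=f_*/3$ for all $j$. So it suffices to bound a single $f_j$. Choose $j$ with $y(\xi+\lambda_j)\ge0$. There $e^{-y}\le1$, and Lemma \ref{energy} gives $|f_j|\le Cd+q^c\sqrt\dev$.
\end{proof}

\subsection{Control of the defect}
\begin{proposition}\label{close}
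$\cD\le n^C\cE$. In particular, every negligible number is $o(1)\cE$.
\end{proposition}

\begin{proof}
Proposition \ref{rigid} handles $d$ and $d_1$.

At a point $z$ with $K(z)\le K_0$, decompose $Y-Y_{\theta_z}$ into frequency pieces. Lemmas \ref{sample} and \ref{energy} bound its value by $n^C(\sqrt A+d)+q^{c}\sqrt\dev$, evaluated at $z$. The other points contribute at most $C\,\E[K;K>K_0/C]$ to the mean of $|Y-Y_{\theta_z}|$. By \eqref{chain} and Lemma \ref{excess}, we get $\E\min(S,S^2)\le n^C\cE+\cO$.

For $|\zeta|\le R/\sqrt3$, use \eqref{flat} and separate the frequencies at $|\xi|=0.9R$. The inner ones are controlled by $J$, and the outer ones carry a Gaussian factor $q^c$. Thus $\E\|(V-V_\theta)(\cdot,\zeta)\|^2$ is negligible. A general $\zeta$ is reduced to this disk by subtracting some $\lambda\in\Lambda_\theta$. By \eqref{amb} and the definition of $d_1$, this costs at most $C(1+|\lambda|/R)^{101}$ times $d_1$ and the preceding norm, apart from $U$-terms. Hence $\E d_2^2\le n^C\cE+\cO$.

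Altogether $\cD\le n^C\cE+\cO$, and $\cO$ can be absorbed.
\end{proof}

\begin{proposition}\label{inner}
For fixed large $T$,
\[
\int_{y\le-T}|y|\,\eta^2d\sigma\le\bigl(C/T+o(1)\bigr)\cE ,
\]
where $C$ does not depend on $T$.
\end{proposition}

\begin{proof}
By \eqref{deep}, the region $y\le-\log^3n$ is negligible. We may assume $K\le e^R$ and $J\le1$. Let $\Sigma_k$ be the set of indices with $k\le-y(\xi)<k+1$, where $T-C\le k\le\log^3n$. For $\xi\in\Sigma_k$, Lemma \ref{energy} gives
\[
b_\xi(0)=e^{y(\xi)}\int k_\xi\,\bar e_\xi\,(Y-Y_\theta)+O(q^c\sqrt\dev),
\]
where the $k_\xi$ form a bounded family of slow kernels. The term $Y_\theta$ contributes nothing here. In particular $|b_\xi(0)|\le Ce^{-k}K+q^c$.

Apply Lemma \ref{count}, with $k^3$ in place of $T$, to the indices of $\Sigma_k$ which are far from the first shell. Their sum of squares is at most
\[
k^C(e^{-k}K+q^c)\,d^2+CQ^2+Ct^2/k^3 .
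\]
Here $\E[Kd^2]\le C\cE$, by Lemma \ref{excess} and Proposition \ref{rigid}.

At most $k^C$ indices remain. If $K\le K_0$, Lemma \ref{sample} gives $|b_\xi(0)|^2\le Ce^{-2k}(A+d^2)+q^c\dev$ for each of them. If $K>K_0$, we use $|b_\xi(0)|^2\le C|b_\xi(0)|\le Ce^{-k}K+q^c$. Therefore
\[
\E\sum_{\Sigma_k}|b_\xi(0)|^2\le\bigl(k^Ce^{-k}+Ck^{-3}+Cn^{-1/2}\bigr)\cE .
\]
Multiply by $k$ and sum.
\end{proof}

\subsection{The adapted test}
Fix a smooth even positive definite function $\beta$ on $\mathbb R$ with $\beta(0)=1$, positive on $(-1,1)$ and zero elsewhere. Put
\[
p=(1+s)\,e^{-y}\beta(y/T).
\]

\begin{proposition}\label{upper}
Fix a large $T$ and $\varepsilon>0$. For large $n$,
\[
\int p\,d\sigma\le6+\varepsilon\cE .
\]
\end{proposition}

\begin{proof}
We use $\delta$, $\Gamma$ and the hexagon of Proposition \ref{fine}. If $d>\delta$, let $e_j=e_{\lambda_j}$. We work on the event $K\le e^R$, $J\le1$. Its complement has negligible probability, and there we only use $Y\ge0$.

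\textit{Step 1: a positive measure.} Let $\Lambda'$ be the lattice generated by the hexagon, and put $h_j=\Gamma*(\bar e_jh)$. For each $z$, Poisson summation shows that the trigonometric series with coefficients $\Gamma*(\bar e_\lambda Y)(z)$, $\lambda\in\Lambda'$, is nonnegative. It has the form
\[
\Gamma*Y(z)+2\Re\sum_{j=0,2,4}h_j(z)e_j+\cN_z ,
\]
where $\cN_z$ is formed from $\cN$ in the same way.

Choose a point $x_0$ and an angle $\alpha$ with $h_j(z)e_j(x_0)=|h_j(z)|e^{i\alpha}$ for $j=0,2,4$. For $l=0,1,2$, let $x_l$ be the point at which these three characters are $\omega^l$ times their values at $x_0$. Let $\mu_z$ give $x_l$ the mass $\frac13(1-\cos(\alpha+2\pi l/3))$. This is a probability measure, and it gives $2\Re\sum h_je_j$ the mean $-\sum|h_j|$. Hence
\begin{equation}\label{point}
\Gamma*Y(z)\ge\sum_{j=0,2,4}|h_j(z)|-\int\cN_z\,d\mu_z .
\end{equation}

\textit{Step 2: the higher harmonics.} Suppose that $d\le\delta$. Then $h_j(z)=1+O(d)$, with a constant depending on $L$ and polynomially on $|z|/R$. When this error is small, take $\alpha$ near $0$. The mass of $x_0$ is then $O(d^2)$. The points $x_1,x_2$ lie within $O(d/R)$ of the honeycomb and have masses $\frac12+O(d)$. Recall that $\cN_\theta=3-\kappa$ and $\nabla\cN_\theta=0$ on the honeycomb. Lemma \ref{energy} therefore gives
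\[
\int\chi(z)\int\cN_z\,d\mu_z\,dz=3-\kappa+\int(\chi*\Gamma)(\cN-\cN_\theta)\,d\mu_\theta+O(q^c\dev).
\]
Where the error in $h_j(z)$ is not small, the bound $O(q^c)$ of that lemma suffices. The same bound proves the formula when $d>\delta$. Its expectation is $3-\kappa+\cO$.

\textit{Step 3: a test function of modulus at most one.} Put
\[
g_j=\beta(\pi\lambda_j\cdot\D/T)\,\Gamma*(\bar e_ja).
\]
The first operator is convolution with a probability measure on a line. By \eqref{flat}, up to a $U$-term, $g_j$ is an average of translates of $\bar e_jV(\cdot,\lambda_j)$. Also
\[
2|V(x,\lambda_j)|\le B(x+\lambda_j/2)+B(x-\lambda_j/2).
\]
So, up to that $U$-term, $|g_j|\le1+k_j*(B-1)$ for a slow kernel $k_j$.

Use this bound to estimate $|h_j|$ from below by $\Re h_j\bar g_j$. The two error terms are multiplied by $h_j$ or $|h_j|$. Replacing these factors by $1$ costs a negligible amount, by \eqref{small}. If $d>\delta$, the error terms are negligible outright. Thus Lemma \ref{Uterm} applies. Integrate \eqref{point} against $\chi$ and take expectations. Since $\E Y=\kappa$, we obtain
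\begin{equation}\label{three}
\E W\le3+\cO,\qquad W=\sum_{j=0,2,4}\Re\int\chi\,h_j\bar g_j .
\end{equation}

\textit{Step 4: comparison with $\sigma$.} Only frequencies of $h$ with $|y|\le T+C$ contribute to $W$. So we may replace $h$ by a smooth truncation to $|y|\le2T$. Put $g=\beta(y/T)(\D)a$ and $W'=\frac12\int\chi\,hg$. Then $\E W'=\frac12\int p\,d\sigma$. Write
\[
h=\sum_je_jh_j+h',\qquad g=\sum_je_jg_j+g' .
\]
Different characters $e_j$ are orthogonal in these integrals, so
\[
W'-W=\tfrac12\int\chi\,\bigl(h'g+(h-h')g'\bigr).
\]
On the spectrum of $\Gamma$ we have $y(\lambda_j+\xi)=\pi\lambda_j\cdot\xi+O(L^2/n)$. Hence $\|h'\|'+\|g'\|'\le C_T\iota+o(1)$. If $d\le\delta$, the term $o(1)$ can be replaced by $o(1)d$.

For $d>\delta$ this gives $|W'-W|\le C_T\iota+o(1)$. For $d\le\delta$ it gives
\[
W'-W=\ell+O\bigl(C_T\iota d+o(1)d^2\bigr),\qquad \ell=\tfrac12\int\chi\,b_\theta(h'+g').
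\]
The functional $\ell$ is linear in $a-a_\theta$ and has the form of Lemma \ref{first}. Its kernel is $O(L^{-2})+o(1)$, because $1-\hat\Gamma=O(L^{-2})$ on the spectrum of $\chi$. Define $\ell$ by the chart also when $d>\delta$; there $|\ell|\le(CL^{-2}+o(1))d^2/\delta$. Lemma \ref{first} and Proposition \ref{rigid} now give
\[
|\E[\ell;\ d\le\delta]|\le\bigl(C_\delta L^{-2}+o(1)\bigr)\cE .
\]
Apply Proposition \ref{fine} with a sufficiently small $\varepsilon$, and take $L$ large. Then $\E W'\le\E W+\varepsilon\cE/4$, and \eqref{three} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{key}}
We have $e^{-y}\ge1-y+\frac13\Omega(y)$ and $\beta(y/T)\ge1-Cy^2/T^2$. Also $\beta\ge c$ on $[-0.9,0]$. So for large $T$,
\[
e^{-y}\beta(y/T)\ge1-y+\tfrac14\Omega(y)\qquad(y\ge-0.9T).
\]
For $y<-0.9T$ the same inequality holds after adding $C|y|$ to the left side. The factor $1+s$ in $p$ changes the integral below by at most $C_T\cE/n$. Hence Propositions \ref{inner}, \ref{LP} and \ref{close} give
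\[
\int p\,d\sigma\ge m_1+I+\tfrac14\Theta-\bigl(C/T+o(1)\bigr)\cE\ge6+\bigl(c-C/T-o(1)\bigr)\cE .
\]
The constants $c$ and $C$ do not depend on $T$. Fix $T$ with $C/T<c/2$, and apply Proposition \ref{upper} with $\varepsilon=c/4$. For large $n$ the two inequalities force $\cE=0$.

By Proposition \ref{close}, $\cD=0$. Thus $S=0$ almost surely, which means that $X=X_\theta$ on the whole plane. \qed

\end{document}
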